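\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\title{Linear equations in primes with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a system of affine-linear forms of finite complexity in $d$ variables, and let $g$ be large. We give an asymptotic formula for the number of points at which every form is a prime with no digit $b$ in base $g$. More generally, we allow any base and any digit restrictions checked by a finite automaton, as long as they leave $N^{d-c}$ integer solutions at scale $N$.
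\end{abstract}

\maketitle

\section{Introduction}

The theorem of Green, Tao, and Ziegler \cite{GT10,GT12,GTZ12} counts the prime solutions of every linear system of finite complexity, and Vinogradov's three primes theorem is its first case. After Maynard \cite{May19,May22} showed that infinitely many primes omit a given digit, Leng and Sawhney \cite{LS24} proved this first case for primes with a missing digit in a large base. We prove the whole theorem for such primes.

A \emph{$(d,t,L)$-system at scale $N$} consists of affine-linear forms $\psi_1,\ldots,\psi_t:\Z^d\to\Z$ with $|\psi_i(0)|\le LN$, whose linear parts $\dot\psi_i$ are nonzero, are pairwise linearly independent, and have coefficients bounded by $L$. Its local factors are
\[\mf{S}_p=\E_{n\in(\Z/p\Z)^d}\prod_{i=1}^t\frac{p}{p-1}\one_{p\nmid\psi_i(n)}.\]

\begin{theorem}\label{thm:missing}
Fix $d,t,L,A\ge1$. There is $c>0$ such that the following holds for every sufficiently large $g$. Let $0\le b<g$, and let $\mc{S}_b$ consist of the positive integers whose base $g$ expansion omits $b$. For any $(d,t,L)$-system at scale $N\ge2$ and any convex $K\subseteq[-N,N]^d$,
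\[\sum_{\substack{n\in K\cap\Z^d\\ \psi_i(n)\in\mc{S}_b}}\prod_{i=1}^t\Lambda(\psi_i(n))=\bigg(\prod_{p\nmid g}\mf{S}_p+O\big((\log N)^{-A}\big)\bigg)\bigg(\frac{g}{\phi(g)}\bigg)^t\sum_{\substack{n\in K\cap\Z^d\\ \psi_i(n)\in\mc{S}_b\\ (\psi_i(n),g)=1}}1+O(N^{d-c}).\]
The implied constants depend only on $d,t,L,A,g$.
\end{theorem}

\begin{remark}
The exponent $c$ does not depend on $g$. For progressions of any fixed length the count on the right is $\gg N^{d-c/2}$ once $g$ is large (Lemma~\ref{lem:count}), so the formula is a true asymptotic. The same holds for $x_1+x_2+x_3=N$ with $N$ odd, by \cite[Sections~2 and~5]{LS24}. We do not compute $c$, and the method does not reach a single missing digit in base $10$.
\end{remark}

The proof does not use the small $L^1$-norm of the Fourier transform of $\mc{S}_b$, and so it applies to arbitrary digit sets. Say that a set $\mc{A}$ of positive integers has \emph{width at most $w$} in base $g$ if, for each $j\ge0$, there are at most $w$ distinct sets among
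\[\mc{A}_{j,a}=\{y\ge0:a+g^jy\in\mc{A}\},\qquad 0\le a<g^j.\]
The set $\mc{S}_b$ has width at most $3$. The width is also bounded if one chooses a set of allowed digits separately at each position, or forbids a word, or takes any automatic set.

\begin{theorem}\label{thm:general}
Fix $d,t,L,A\ge1$. There is $c>0$ such that for all $g\ge2$ and $w\ge1$ there is a squarefree $W=W(d,t,L,A,g,w)$ with the following property. Let $\mc{A}_1,\ldots,\mc{A}_t$ have width at most $w$ in base $g$. For any $(d,t,L)$-system at scale $N\ge 2$ and any convex $K\subseteq[-N,N]^d$,
\[\sum_{\substack{n\in K\cap\Z^d\\ \psi_i(n)\in\mc{A}_i}}\prod_{i=1}^t\Lambda(\psi_i(n))=\bigg(\prod_{p\nmid W}\mf{S}_p+O\big((\log N)^{-A}\big)\bigg)\bigg(\frac{W}{\phi(W)}\bigg)^t\sum_{\substack{n\in K\cap\Z^d\\ \psi_i(n)\in\mc{A}_i\\ (\psi_i(n),W)=1}}1+O(N^{d-c}).\]
The implied constants depend only on $d,t,L,A,g,w$.
\end{theorem}

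\begin{remark}
The modulus $W$ is needed because a digit set can be biased modulo small primes not dividing $g$. By Lemma~\ref{lem:count}, the theorem gives in every base an asymptotic for $r$-term progressions of primes in which a small positive proportion of the digits is prescribed, at arbitrary positions. For a single prime this is due to Bourgain \cite{Bou15} and Swaenepoel \cite{Swa20}.
\end{remark}

Both results rest on a Gowers norm estimate. Let
\[\Lambda_Q(x)=\sum_{q\le Q}\frac{\mu(q)}{\phi(q)}\sum_{a\in(\Z/q\Z)^\ast}e(ax/q).\]

\begin{theorem}\label{thm:gowers}
Fix $s\ge2$ and $0<\kappa\le1/100$. There is $c>0$ such that the following holds for all large $X$, with $Q=X^\kappa$. Let $1=P_0\mid P_1\mid\cdots\mid P_J$ satisfy $P_J>X$ and $P_i/P_{i-1}\le X^c$. Let
\begin{equation}\label{eq:f}
f(x)=\prod_{i=1}^J\varphi_i(\lfloor x/P_{i-1}\rfloor),
\end{equation}
where each $\varphi_i$ is an arbitrary $1$-bounded function on $\Z/(P_i/P_{i-1})\Z$. Then
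\[\|(\Lambda-\Lambda_Q)f\one_{[X]}\|_{U^s[X]}\le X^{-c}.\]
\end{theorem}

Two recent papers are close to this one. Huang \cite{Hua26} showed that for $g\ge10$ every relatively dense set of primes in $\mc{S}_b$ contains progressions of the optimal length. That proof transfers the density Hales--Jewett theorem. It works in much smaller bases than ours, but it gives no asymptotic and does not address general systems. Menon \cite{Men26} proved power-saving Gowers uniformity, relative to all primes, for primes whose digit sum lies in a residue class, and also considered preassigned digits with a logarithmic saving. Other related results are the prime number theorems of Mauduit and Rivat \cite{MR10} and M\"ullner \cite{Mul17}, the count by Han, Rahimi, and Yang \cite{HRY26} of three-term progressions with a restricted common difference, and the work of Shao and Sun \cite{SS26} on linear equations in Piatetski--Shapiro primes.

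\subsection{Sketch of proof}
The sets $\mc{A}_i$ are sparse by a power of $N$, so we must save a power when replacing $\Lambda$ by $\Lambda_Q$. The inverse theorem for the Gowers norms, even with the quasipolynomial bounds of \cite{LSS24}, loses too much for this, and we do not use it. Our one deep input is the recently established zero-free half-plane for Dirichlet $L$-functions \cite{Ope26}. With the approximation theorem of Green \cite{Gre24}, it shows that $F=\Lambda-\Lambda_Q$ is small in $U^2$.

We first treat $f=1$, by showing that $F$ is large in $U^s$ whenever it is large in $U^{s+1}$. In that case a convolution $\sum_{mn=x}\alpha_m\beta_n$ correlates with a dual function of $F$. The strength of this correlation is itself a structured function of $m$, which lets us assume that $m=qr$ with $r$ small. Taking $s-1$ derivatives, we find frequencies $\xi_r$ which behave like a polynomial in $r$, while $r\xi_r$ is constant. Since $1/r$ is not a polynomial, these frequencies must lie in major arcs, and this lowers the degree.

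Next we insert $f$. Group the digits into $J$ blocks of nearly equal length, with $J$ fixed. We show that if $Ff$ correlates with a dual function of order $s$, then each $\varphi_i$ away from the two ends is large in $U^s$. To remove another block from a sum over $mn$, we shift $n$ by integers $h$ for which $mh$ nearly vanishes on that block. For typical $m$ these shifts still move the $i$th block freely. The other blocks can be merged into at most $23$ groups, so the order $s$ does not depend on $J$. We may therefore replace the $\varphi_i$ by dual functions, one at a time. Only four blocks remain, and fixing them costs $X^{4/J}$, which the case $f=1$ absorbs when $J$ is large.

For the main term we condition on carries to obtain product sets, as in \cite{LS24}, and use large sieve and $L^\infty$ estimates modeled on those of Maynard \cite{May19}. Several other ideas are borrowed. Degree lowering is due to Peluse and Prendiville \cite{PP24}, and replacing a function by a dual function is the ``stashing'' of Manners \cite{Man21}. Lemma~\ref{lem:freq} adapts a Cauchy--Schwarz argument of Gowers \cite{Gow01}, and Lemma~\ref{lem:concat} is a concatenation result in the sense of \cite{TZ16,KKL24}. Removing digits from Type II sums by suitable shifts goes back to \cite{MR10}. Green and Sawhney \cite{GS24} controlled Type II sums for a product weight by Gowers norms of its factors.

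\subsection{Notation}
We write $[X]=\{1,\ldots,\lfloor X\rfloor\}$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. The relation $m\sim M$ means $M/2<m\le M$. Let $\mc{C}$ denote complex conjugation, and put
\[\Delta_{h_1,\ldots,h_s}u(x)=\prod_{\omega\in\{0,1\}^s}\mc{C}^{|\omega|}u(x+\omega\cdot h).\]
On a finite abelian group, $\|u\|_{U^s}^{2^s}=\E_{x,h}\Delta_hu(x)$. For $u$ supported in an interval of length $O(X)$, we put $\|u\|_{U^s[X]}^{2^s}=X^{-s-1}\sum_{x,h}\Delta_hu(x)$. This is comparable to the norm in a cyclic group whose order is about a large constant times $X$.

Theorem~\ref{thm:gowers} is proved by contradiction along a sequence $X\to\infty$, and we pass to subsequences freely. We write $Y\lesssim Z$, or $Z\gtrsim Y$, for $|Y|\le X^{o(1)}Z$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\ll$ may depend on all fixed parameters unless we say otherwise.

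\section{Linear patterns in sets of bounded width}

We begin by splitting the set of integer solutions into product sets. Write
\[\mc{N}=\{n\in K\cap\Z^d:\psi_i(n)\in\mc{A}_i\text{ for all }i\},\]
and let $\mathbf{e}_1,\ldots,\mathbf{e}_d$ be the standard basis of $\Z^d$.

\begin{definition}
A \emph{product set} with $k$ digits in base $G$ is a set $\mc{P}=n_0+\sum_{0\le j<k}G^j\mc{B}_j$, where $n_0\in\Z^d$ and $\mc{B}_j\subseteq\{0,\ldots,G-1\}^d$. It is \emph{$(\eps,q_0)$-regular} if:
\begin{itemize}
\item $|\mc{P}|\ge G^{(d-\eps)k}$;
\item whenever $|\mc{B}_j|\ge G^{d-1/2}$ and $1\le i\le d$, two points of $\mc{B}_j$ differ by $a\mathbf{e}_i$ for some $a\mid q_0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:decomp}
Fix $0<\eps<1$, and let $G$ be a power of $g$ which is large in terms of $d,t,L,w,\eps$. Then $\mc{N}$ is a disjoint union of $(\eps,G!)$-regular product sets with $k=\lfloor\log N/(2\log G)\rfloor$ digits in base $G$, and a set of size $O(N^{d-\eps/4})$. If every $\mc{A}_i$ is $\mc{S}_b$ and $G=g$, then the product sets are $(\eps,1)$-regular.
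\end{lemma}

\begin{proof}
Tile $\Z^d$ by cubes $n_0+\{0,\ldots,G^k-1\}^d$ with $n_0\in G^k\Z^d$. By convexity, the cubes which meet $K$ without lying inside it contain $O(N^{d-1/2})$ points. Fix a cube inside $K$, and write its points as $n=n_0+\sum_{j<k}v_jG^j$.

Define the carry $\kappa_{i,j}$ by
\[\lfloor\psi_i(n)/G^j\rfloor=\kappa_{i,j}+\lfloor\psi_i(0)/G^j\rfloor+\dot\psi_i(\lfloor n/G^j\rfloor),\]
so that $|\kappa_{i,j}|\le dL+1$. The \emph{state} of $n$ at level $j$ records, for each $i$, this carry and the set
\[\{y\ge0:(\psi_i(n)\bmod G^j)+G^jy\in\mc{A}_i\}.\]
There are at most $C=C(d,t,L,w)$ states at each level. Let $z_i$ be the sum of $\kappa_{i,j}$, $\dot\psi_i(v_j)$, and the $j$th digit of $\psi_i(0)$. Then the $j$th digit of $\psi_i(n)$ is $z_i\bmod G$, and $\kappa_{i,j+1}=\lfloor z_i/G\rfloor$. Hence the state at level $j+1$ is determined by $v_j$ and the state at level $j$. The state at level $k$ determines whether $n\in\mc{N}$.

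Fixing all the states therefore splits the part of $\mc{N}$ in the cube into at most $C^k$ product sets. If $G\ge C^{2/\eps}$, then those with fewer than $G^{(d-\eps)k}$ points cover a proportion at most $G^{-\eps k/2}\ll N^{-\eps/4}$ of the cube. We discard them. If $|\mc{B}_j|\ge G^{d-1/2}$, then in each coordinate direction some line contains at least $G^{1/2}$ points of $\mc{B}_j$. This gives $(\eps,G!)$-regularity.

For $\mc{S}_b$ and $G=g$, the new state depends only on the old state, the values $\lfloor z_i/g\rfloor$, and whether each $z_i\bmod g$ is $0$, $b$, or neither. Along a coordinate line each $z_i$ is constant, or is strictly monotone with range of length at most $Lg$. Thus $\mc{B}_j$ meets the line in a number of intervals bounded in terms of $t$ and $L$. For large $g$, one of these contains two consecutive points.
\end{proof}

\begin{lemma}\label{lem:residue}
If a product set $\mc{P}$ in base $G$ meets a residue class modulo $W\Z^d$, then at least $G^{-dW^d}|\mc{P}|$ of its points lie in that class.
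\end{lemma}

\begin{proof}
A uniform point of $\mc{P}$, reduced modulo $W$, is a sum $Z$ of independent variables whose atoms have mass at least $G^{-d}$. Suppose that a subsum has smaller support than $Z$. Then adding some other summand enlarges its support, since otherwise each remaining summand is supported in a coset of the stabilizer of that support. Hence some subsum of at most $W^d$ terms has support as large as that of $Z$. Conditionally on the other terms, $Z$ still takes each of its values, with probability at least $G^{-dW^d}$.
\end{proof}

The last lemma of this section is used only for the remarks in the introduction.

\begin{lemma}\label{lem:count}
Fix $r\ge3$, $c>0$, and $W\ge1$. Suppose that either
\begin{itemize}
\item $\mc{A}=\mc{S}_b$, where $g$ is large in terms of $r,c$, and $W\mid g$; or
\item $N$ is a power of $g$, and $\mc{A}$ consists of the positive integers below $N$ with prescribed digits in at most $c'\log N$ positions. Here $c'$ is small in terms of $r,c,g$, and the units digit, if prescribed, is coprime to $g$.
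\end{itemize}
Then for large $N$ there are $\gg N^{2-c}$ increasing $r$-term progressions in $\mc{A}\cap[N]$ with all terms coprime to $W$.
\end{lemma}

\begin{proof}
Let $G=g$ in the first case, and let $G$ be a large power of $g$ in the second. We choose the lowest $\lfloor\log_GN\rfloor$ base $G$ digits of the first term $x$ and the difference $y$. Higher digits are zero, apart from prescribed digits of $x$. At position $0$, and at positions containing a prescribed digit, give $y$ the digit $0$ and give $x$ an allowed digit, coprime to $g$ at position $0$. Elsewhere choose digits $1\le u,v<G/r$, requiring in the first case that $u+jv\ne b$ for $0\le j<r$.

No carries occur in $x+jy$, and each free position offers $\Omega_r(G^2)$ choices. This gives $\gg N^{2-c}$ progressions with terms coprime to $g$. In the second case $(x,y)$ equidistributes modulo any fixed integer coprime to $g$, since each free digit ranges over an interval. So a positive proportion of the progressions have all terms coprime to $W$.
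\end{proof}

\section{Fourier estimates for product sets}

Let $\mc{P}$ be an $(\eps,q_0)$-regular product set with $k$ digits in base $G$, where $G$ and $q_0$ are fixed and $k$ is large. For $\Theta\in(\mathbf{Q}/\Z)^d$, let $q(\Theta)$ be its order, and put
\[\rho(\Theta)=|\E_{n\in\mc{P}}e(\Theta\cdot n)|=\prod_{j<k}|\E_{v\in\mc{B}_j}e(G^j\Theta\cdot v)|.\]
Large denominators are handled on average.

\begin{lemma}\label{lem:sieve}
For $2\le Y\le G^{k/40}$, the sum of $\rho(\Theta)$ over all $\Theta$ with $q(\Theta)$ squarefree and at most $Y$ is $O(Y^{8\eps})$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil2\log_GY\rceil\le k/10$, and take $\lfloor k/\ell\rfloor$ disjoint windows of $\ell$ consecutive positions. Fewer than $k/(4\ell)$ of them have $\prod|\mc{B}_j|<G^{(d-4\eps)\ell}$, so we can choose two which do not.

A chosen window starting at $j$ contributes to $\rho(\Theta)$ the factor $|\E_{n\in\mc{P}'}e(G^j\Theta\cdot n)|$, where $\mc{P}'\subseteq[0,G^\ell)^d$ has at least $G^{(d-4\eps)\ell}$ points. On points of squarefree order the map $\Theta\mapsto G^j\Theta$ is at most $G^d$-to-one, and distinct images are $Y^{-2}$-separated. The large sieve \cite{Hux68} states that
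\[\sum_\xi\Big|\sum_{n\in[0,G^\ell)^d}a_ne(\xi\cdot n)\Big|^2\ll(G^\ell+Y^2)^d\sum_n|a_n|^2\]
for $Y^{-2}$-separated points $\xi$. So the squares of this factor sum to $O(G^{4\eps\ell})=O(Y^{8\eps})$. Apply Cauchy--Schwarz to the two windows.
\end{proof}

Small denominators are handled one at a time.

\begin{lemma}\label{lem:small}
Let $\eps=1/(100A)$. If $q(\Theta)\le k^{2A}$ has a prime factor not dividing $Gq_0$, then $\rho(\Theta)\le\exp(-\Omega(\sqrt k))$.
\end{lemma}

\begin{proof}
Choose a coordinate $\theta$ of $\Theta$ whose denominator has such a factor, and let $x_j=\|G^jq_0\theta\|\ge k^{-2A}$. We have $x_{j+1}\le Gx_j$, with equality when $x_j<1/(2G)$. Hence any $\ell=\lceil2A\log_Gk\rceil$ consecutive indices include one with $x_j\ge1/(2G)$. The $\lfloor(\log_Gk)/4\rfloor$ indices before such an index satisfy
\[x_j\ge k^{-1/4}/(2G).\]
Considering windows of length $2\ell$, we see that this bound holds for at least $(1/(16A)-o(1))k$ indices $j<k$.

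At most $2\eps k$ indices have $|\mc{B}_j|<G^{d-1/2}$, and removing them leaves $\Omega(k)$ indices. For each of these, regularity gives two points of $\mc{B}_j$ whose phases differ by at least $x_j/q_0$. The corresponding factor of $\rho(\Theta)$ is at most $1-\Omega(k^{-1/2})$.
\end{proof}

\section{The approximant and its Type I/II decomposition}

Fix $0<\kappa\le1/100$, and from now on let
\[Q=X^\kappa,\qquad F=(\Lambda-\Lambda_Q)\one_{[X]}.\]
Expanding the Ramanujan sums gives
\begin{equation}\label{eq:sieve}
\Lambda_Q(x)=\sum_{m\mid x,\ m\le Q}\lambda_m,\qquad\lambda_m=m\sum_{q\le Q,\ m\mid q}\frac{\mu(q)\mu(q/m)}{\phi(q)}\ll(\log X)^2.
\end{equation}
In particular $|F|\lesssim1$.

\begin{proposition}\label{prop:U2}
We have $\sup_\theta|\sum_xF(x)e(\theta x)|\lesssim XQ^{-1/6}$, and hence $\|F\|_{U^2[X]}\lesssim Q^{-1/12}$.
\end{proposition}

\begin{proof}
Let $\sigma_0\le1/9$ and $Q\le X^{\sigma_0}$. Green \cite[Proposition~4.6]{Gre24} (restated as \cite[Proposition~4.3]{LS24}) proves the first bound with $\Lambda_Q$ corrected by one term for each zero, with real part at least $1-\sigma_0$ and height at most $Q$, of a Dirichlet $L$-function of conductor at most $Q$. By \cite{Ope26}, no Dirichlet $L$-function has a zero with real part greater than $7/8$. (This also follows from the Alp\"oge--Claude theorem; see \cite[Theorem~1.1]{Ban26}.) So for $\sigma_0=1/100$ there are no correction terms. The second bound follows by Parseval.
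\end{proof}

\begin{definition}
A \emph{piece} is a function $\gamma(x)=\sum_{mn=x}\alpha_m\beta_n$ with $\alpha,\beta$ $1$-bounded and supported on $m\sim M$ and $n\in[H]$, where $1\le M\le2X^{1/2}$ and $H=\lfloor2X/M\rfloor$. We require either that $\beta$ is the indicator of an interval (\emph{Type I}) or that $M\ge X^{1/4}$ (\emph{Type II}).
\end{definition}

\begin{lemma}\label{lem:pieces}
If $u:\Z\to\mathbf{C}$ is $1$-bounded and $|\sum_xF(x)u(x)|\gtrsim X$, then $|\sum_x\gamma(x)u(x)e(\theta x)|\gtrsim X$ for some piece $\gamma$ and some $\theta\in\R$.
\end{lemma}

\begin{proof}
With $U=X^{1/4}$, Vaughan's identity reads
\[\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1).\]
The first term is negligible. Split the others dyadically, and write $\log n=\sum_{2\le j\le n}\log\frac{j}{j-1}$. On $[X]$, the second and third terms and \eqref{eq:sieve} become combinations of Type I pieces. The fourth becomes a combination of Type II pieces, where $m$ is the variable with the smaller dyadic range. The coefficients have total mass $X^{o(1)}$. Finally expand $\one_{[X]}$ as a Fourier integral, of total mass $O(\log X)$.
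\end{proof}

\section{Proof of the main theorems given Lemmas \ref{lem:lower}, \ref{lem:block}, and \ref{lem:main}}

We test $F$ against the following class of functions.

\begin{definition}
A \emph{dual function of order $s$} is a function on $\Z$ of the form
\[D(x)=\E_{z\in\Gamma}\prod_{j=1}^su_j(z+xv_j),\]
where $\Gamma$ is a compact abelian group, $v_j\in\Gamma$, and the $u_j$ are measurable and $1$-bounded.
\end{definition}

For $s\ge2$ this class contains $e(\theta x)$ and all dual functions of lower order. It is closed under products, conjugation, and $x\mapsto mx$. The next lemma collects standard properties, whose proofs are in Appendix~\ref{app}.

\begin{lemma}\label{lem:dual}
Let $s\ge2$, and let $D$ be a dual function of order $s$.
\begin{enumerate}
\item For each $x$, the function $D(x+h_1+\cdots+h_s)$ is an average of products $\prod_j\zeta_j(h)$, where $\zeta_j$ is $1$-bounded and does not depend on $h_j$.
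\item If $u$ is supported in an interval of length $X$, then $|\sum_xu(x)D(x)|\ll X\|u\|_{U^s[X]}$.
\item For $1$-bounded $\varphi$ on $\Z/V\Z$, let $\mc{D}\varphi(x)=\E_{h}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\mc{C}^{|\omega|}\varphi(x+\omega\cdot h)$, so that $\E\,\varphi\mc{D}\varphi=\|\varphi\|_{U^s}^{2^s}$. Then $\mc{D}\varphi$ is a dual function of order $s$.
\item In addition, let $P$ be a positive integer and $0<\eps<1/2$. There are $\lambda\ge(\eps/s)^s$ and a dual function $D'$ of order $s+1$ with $|D'|\le\lambda$, such that $D'(x)=\lambda\mc{D}\varphi(\lfloor x/P\rfloor)$ whenever $\|x/P\|>\eps$.
\end{enumerate}
\end{lemma}

The following three lemmas are proved in Section~\ref{sec:proofs}. The first lowers the degree.

\begin{lemma}\label{lem:lower}
Fix $s\ge2$. If $\|F\|_{U^{s+1}[X]}\gtrsim1$, then $\|F\|_{U^s[X]}\gtrsim1$.
\end{lemma}

The second controls a block of digits. It is essential that the order of the norm does not depend on $J$.

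\begin{lemma}\label{lem:block}
Fix $s\ge50$ and a multiple $J\ge100$ of $20$. Let $1=P_0\mid\cdots\mid P_J$ satisfy $P_i=X^{i/J+o(1)}$, and let $f$ be as in \eqref{eq:f}. Suppose that $|\sum_x\gamma(x)f(x)D(x)|\gtrsim X$ for a piece $\gamma$ and a dual function $D$ of order $s$. Then $\|\varphi_i\|_{U^s}\gtrsim1$ for $3\le i\le J-2$.
\end{lemma}

The third evaluates the model sum.

\begin{lemma}\label{lem:main}
Consider a $(d,t,L)$-system at a large scale $N$, and let $X=(d+1)LN$ and $\kappa=1/(100t)$. Let $\mc{P}$ be a $(1/(100A),q_0)$-regular product set with $k=\lfloor\log N/(2\log G)\rfloor$ digits in base $G$. Let $W$ be the product of the primes dividing $Gq_0$, and let $\mc{P}^\ast$ be the set of $n\in\mc{P}$ with every $\psi_i(n)$ coprime to $W$. Then
\[\sum_{n\in\mc{P}^\ast}\prod_{i=1}^t\Lambda_Q(\psi_i(n))=\bigg(\prod_{p\nmid W}\mf{S}_p+O\big((\log N)^{-A}\big)\bigg)\bigg(\frac{W}{\phi(W)}\bigg)^t|\mc{P}^\ast|.\]
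\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
If the theorem fails, there is a sequence $X\to\infty$ along which $\max_iP_i/P_{i-1}\lesssim1$ and $\|Ff\|_{U^s[X]}\gtrsim1$. Lemma~\ref{lem:dual}(3), applied in a cyclic group of order $O(X)$, gives a dual function $D$ of order $s$ with
\begin{equation}\label{eq:corr}
\Big|\sum_xF(x)f(x)D(x)\Big|\gtrsim X.
\end{equation}
We may increase $s$ so that $s\ge50$. By Proposition~\ref{prop:U2} and Lemma~\ref{lem:lower}, there is $c_0>0$ such that $\|F\|_{U^{s+1}[X]}\le X^{-c_0}$ for large $X$. Drop the digits which vanish throughout $[X]$, and merge consecutive digits. In this way we may assume that $J$ is a fixed multiple of $20$ with $J>\max(100,4/c_0)$, and that $P_i=X^{i/J+o(1)}$.

Take $3\le i\le J-2$ and put $V=P_i/P_{i-1}$. The sum in \eqref{eq:corr} equals $X\E_{y\in\Z/V\Z}\varphi_i(y)u(y)$, where $u$ does not depend on $\varphi_i$. Each value of $\lfloor x/P_{i-1}\rfloor\bmod V$ is taken by $O(X/V)$ integers $x\in[X]$, so $\|u\|_\infty\lesssim1$. By Cauchy--Schwarz, $\E|u|^2\gtrsim1$. Thus \eqref{eq:corr} still holds with $\varphi_i$ replaced by $\ol u/\|u\|_\infty$. Lemmas~\ref{lem:pieces} and~\ref{lem:block} now give $\|u\|_{U^s}\gtrsim1$. This says that \eqref{eq:corr} holds with $\varphi_i$ replaced by $\mc{D}(u/\|u\|_\infty)$. The new factor is again a $1$-bounded function on $\Z/V\Z$, and $D$ has not changed. We can therefore make this replacement for $i=3,\ldots,J-2$ in turn.

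Next apply Lemma~\ref{lem:dual}(4) to these factors. Replacing each by the corresponding $1$-bounded function $D'/\lambda$ changes $f$ at $O(\eps X)$ points of $[X]$, for any $\eps\gtrsim1$. Choosing $\eps$ small enough, we obtain a dual function $D''$ of order $s+1$ with
\[\Big|\sum_xF(x)D''(x)\prod_{i\in\{1,2,J-1,J\}}\varphi_i(\lfloor x/P_{i-1}\rfloor)\Big|\gtrsim X.\]
We can partition $[X]$ into $\lesssim X^{4/J}$ progressions on which the last product is constant. The indicator of a progression is a Fourier integral of total mass $O(\log X)$. So Lemma~\ref{lem:dual}(2) gives $\|F\|_{U^{s+1}[X]}\gtrsim X^{-4/J}$, contradicting the choice of $J$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:missing} and~\ref{thm:general}]
We may assume that $N$ is large. Apply Lemma~\ref{lem:decomp} with $\eps=1/(100A)$. Take $G=g$ and $q_0=1$ for Theorem~\ref{thm:missing}, and $q_0=G!$ for Theorem~\ref{thm:general}. Define $X,\kappa,W$ as in Lemma~\ref{lem:main}. The set $\mc{A}_i^\ast=\{x\in\mc{A}_i:(x,W)=1\}$ has width at most $wW$. Replacing $\mc{A}_i$ by $\mc{A}_i^\ast$ changes the sum weighted by $\Lambda$ by at most $N^{d-1+o(1)}$.

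Let $c_1$ be the exponent in Theorem~\ref{thm:gowers} for $s=t+1$; it depends only on $t$. Let $g^\ell$ be the largest power of $g$ not exceeding $X^{c_1}$, and let $P_j=g^{j\ell}$. Only $O(1/c_1)$ of these are at most $X$. Split $\mc{A}_i^\ast\cap[X]$ according to the sets $(\mc{A}_i^\ast)_{j\ell,\,x\bmod P_j}$ for all $j$ with $P_{j-1}\le X$. Each of these sets is determined by the previous one and one block of digits, and the last determines membership. Thus on $[X]$ the indicator of $\mc{A}_i^\ast$ is a sum of $O(1)$ functions of the form \eqref{eq:f}, and
\[\|F\one_{\mc{A}_i^\ast}\|_{U^{t+1}[X]}\ll X^{-c_1}.\]

By Lemma~\ref{lem:gvn} we may replace each $\Lambda$ by $\Lambda_Q$, with total error at most $N^{d-c_1/(t+2)+o(1)}$. The exceptional set in Lemma~\ref{lem:decomp} contributes at most $N^{d-\eps/4+o(1)}$. Summing Lemma~\ref{lem:main} over the product sets gives both formulas, with $c$ independent of $g$ and $w$.
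\end{proof}

\section{Proof of Lemmas \ref{lem:lower}, \ref{lem:block}, and \ref{lem:main}}\label{sec:proofs}

\subsection{Lowering the degree}
In this subsection $s\ge2$ is fixed, and we divide $F$ by $X^{o(1)}$ so that it is $1$-bounded. For $h\in\Z^s$ let $\sigma(h)=X^{-1}\sum_y\Delta_hF(y)$. For positive integers $m,m_i\le X$, and $1$-bounded $u$ supported on $[X]$, define
\begin{align*}
[m_1,\ldots,m_s]&=\frac{m_1\cdots m_s}{X^s}\sum_{h\in\Z^s}\sigma(m_1h_1,\ldots,m_sh_s),\\
T_m(u,\eta)&=\frac{m}{X^2}\sum_{h,y\in\Z}e(\eta h)\Delta_{mh}u(y)=\frac{m}{X^2}\sum_{0\le a<m}\Big|\sum_nu(a+mn)e(-\eta n)\Big|^2.
\end{align*}
Then $0\le T_m\le2$ and $[1,\ldots,1]=\|F\|_{U^s[X]}^{2^s}$. The bracket is symmetric and $O(1)$, and
\begin{equation}\label{eq:bracket}
[m_1,\ldots,m_s]=\frac{m_2\cdots m_s}{X^{s-1}}\sum_{h_2,\ldots,h_s}T_{m_1}(\Delta_{m_2h_2,\ldots,m_sh_s}F,0).
\end{equation}
In the definition of the bracket, the sum over $h_2$ is nonnegative when the other variables are fixed. So restricting $h_1$, or inserting a phase $e(\eta h_1)$, can only decrease the sum in absolute value. This gives
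\begin{align}
[am_1,m_2,\ldots,m_s]&\le a[m_1,\ldots,m_s],\label{eq:drop}\\
(m/X)^{s-1}\sum_{h'\in\Z^{s-1}}T_m(\Delta_{mh'}F,\eta)&\le[m,\ldots,m].\label{eq:untwist}
\end{align}
Finally, suppose that $|h_i|\le2X/M$ for all $i$. Viewing $F$ on a cyclic group of order $O(X)$, we see that $m\mapsto\sigma(mh)$ agrees on $[M]$ with a constant multiple of a dual function of order $2^s$. The constant is $O(1)$ and does not depend on $h$.

Our first tool supplies a small factor of $m$.

\begin{lemma}\label{lem:insert}
Fix $\ell\ge2$. There is $C$ such that the following holds for $0<\delta\le1/2$, $R\ge\delta^{-C}$, and $M\ge R^C$. Suppose that for $m\sim M$ the function $\Phi$ is nonnegative and equals an average of dual functions of order $\ell$. If $\sum_{m\sim M}\Phi(m)\ge\delta M$, then
\[\sum_{R\le r\le2R}\ \sum_{q:\,qr\sim M}\Phi(qr)\gg\delta M/\log R.\]
\end{lemma}

\begin{proof}
Let $\nu(m)=\E_p\,p\one_{p\mid m}$, averaged over the primes $p\in[R,2R]$. By positivity it suffices to show that $\sum_{m\sim M}\Phi(m)\nu(m)\ge\delta M/2$. By Lemma~\ref{lem:dual}(2), this follows from
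\[\|(\nu-1)\one_{(M/2,M]}\|_{U^\ell[M]}^{2^\ell}\ll(\log R)^{2^\ell}/R.\]
Expand the left side, with a prime $p_\omega$ at each vertex. Up to a bounded factor and an error $R^{O(1)}/M$, each term is the mean of $\prod_\omega(p_\omega\one_{p_\omega\mid m+\omega\cdot h}-1)$ over a full period. This mean factors over the distinct primes. A prime which occurs once contributes $0$. A prime $p$ which occurs $j\ge2$ times contributes $O(p^{j-2})$, since any two vertices are independent modulo $p$. So the tuples with exactly $a\ge1$ distinct primes contribute
\[\ll(R/\log R)^{a-2^\ell}R^{2^\ell-2a}\le(\log R)^{2^\ell}/R.\qedhere\]
\end{proof}

The next lemma is where we use that $1/r$ is not a polynomial.

\begin{lemma}\label{lem:freq}
Fix $\ell\ge1$. There is $C$ such that the following holds for $0<\delta\le1/2$, $R\ge\delta^{-C}$, and $qR^C\le X$. Let
\[u_r(y)=\prod_{j=1}^\ell F_j(y+c_jqr),\]
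where the $F_j$ are $1$-bounded and the $c_j$ are integers with $|c_j|\le2\ell X/(qR)$. Suppose that each $u_r$ is supported on $[X]$. Let $\mc{R}\subseteq[R,2R]$ be a set of at least $\delta R$ integers, each satisfying $T_{qr}(u_r,\eta)\ge\delta$.
\begin{enumerate}
\item There is an integer $1\le E\le R^C$ with $\|E\eta\|\le qR^C/X$.
\item If $\eta=0$, there are $r\in\mc{R}$ and $1\le a\le\delta^{-C}$ with $T_{qa}(u_r,0)\ge\delta^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[v_r(y)=\frac{qr}{2X}\sum_he(\eta h)\ol{u_r(y+qrh)}.\]
Then $|v_r|\le1$ and $v_r(y+qr)=e(-\eta)v_r(y)$, while $\sum_yu_r(y)v_r(y)=XT_{qr}(u_r,\eta)/2$. With $v(r,y)=v_r(y)\one_{r\in\mc{R}}\one_{y\in[X]}$ we get
\[\sum_{r,y}v(r,y)\prod_jF_j(y+c_jqr)\ge\delta^2RX/2.\]
Shift $(r,y)$ by $\sum_ja_j(1,-c_jq)$ and average over $a_j\in[R]$. The factor $F_j$ does not depend on $a_j$, and only $O(RX)$ base points contribute. So \eqref{eq:box} and H\"older's inequality give
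\[\sum_r\sum_{|h_1|,\ldots,|h_\ell|\le R}\Big|\sum_y\prod_{\omega\in\{0,1\}^\ell}\mc{C}^{|\omega|}v\Big(r_\omega,\,y-q\sum_j\omega_jc_jh_j\Big)\Big|\gg\delta_1R^{\ell+1}X,\]
where $r_\omega=r+\omega\cdot h$ and $\delta_1=\delta^{2^{\ell+1}}$.

For $\gg\delta_1R^{\ell+1}$ tuples $(r,h)$ the inner sum is $\gg\delta_1X$, and in particular every $r_\omega$ lies in $\mc{R}$. Only $O(R^\ell)$ tuples have some $h_j=0$. For any $B\ge1$, only $O(R^{\ell+1}/B)$ tuples have $(r,r_\omega)>B$ for some $\omega\ne0$. We may thus fix a tuple with a large inner sum, with every $h_j\ne0$, and with $(r,r_\omega)\ll1/\delta_1$ for all $\omega\ne0$. The inner sum runs over an interval $\mc{I}\subseteq[X]$, and we have
\[\Big|\sum_{y\in\mc{I}}U(y)\Big|\gg\delta_1X,\qquad U(y)=\prod_\omega\mc{C}^{|\omega|}v_{r_\omega}\Big(y-q\sum_j\omega_jc_jh_j\Big).\]

Let $\Pi=\prod_\omega r_\omega$ and $E=\sum_\omega(-1)^{|\omega|}\Pi/r_\omega$. Up to sign, $E/\Pi$ is $h_1\cdots h_\ell$ times an average of the $\ell$th derivative of $1/x$ over points of $[R,2R]$. Hence $E\ne0$. Since $U(y+q\Pi)=e(-E\eta)U(y)$, shifting the sum by $q\Pi$ gives $\|E\eta\|\delta_1X\ll q\Pi$. As $\Pi\le(2R)^{2^\ell}$, this proves (1) with $|E|$.

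If $\eta=0$, then $U$ has period $q\Pi$, and its mean is $\gg\delta_1$ in absolute value. The factors with $\omega\ne0$ have period $q\Pi/r$. We may therefore replace $v_r$ by its average over shifts by multiples of $qa$, where $a=(r,\Pi/r)\ll\delta_1^{-2^\ell}$. That average is $\frac{qa}{2X}\sum_h\ol{u_r(y+qah)}$, and its mean square is $T_{qa}(u_r,0)/4$. Cauchy--Schwarz gives (2).
\end{proof}

Part (2) allows us to remove a small factor from the bracket.

\begin{lemma}\label{lem:concat}
There is $C=C(s)$ such that the following holds for $0<\delta\le1/2$, $R\ge\delta^{-C}$, and $qR^C\le X$. If $\sum_{R\le r\le2R}[qr,\ldots,qr]\ge\delta R$, then $[q,\ldots,q]\ge\delta^C$.
\end{lemma}

\begin{proof}
Suppose that $\sum_r[qr,\ldots,qr,q,\ldots,q]\ge\delta^{O(1)}R$, where the first $j\ge1$ entries are $qr$. It suffices to deduce the same statement for $j-1$. Put
\[u_{r,h}=\Delta_{qrh_2,\ldots,qrh_j,qh_{j+1},\ldots,qh_s}F.\]
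Let $h$ range over the box with $|h_i|\le X/(qR)$ for $i\le j$ and $|h_i|\le X/q$ for $i>j$. Outside this box $u_{r,h}=0$. By \eqref{eq:bracket},
\[\E_h\sum_rT_{qr}(u_{r,h},0)\ge\delta^{O(1)}R.\]
So for a proportion $\delta^{O(1)}$ of the $h$, there are $\delta^{O(1)}R$ values of $r$ with $T_{qr}(u_{r,h},0)\ge\delta^{O(1)}$. For such $h$, the functions $u_{r,h}$ have the form required in Lemma~\ref{lem:freq}, with $\ell=2^{s-1}$. At least half of these $r$ satisfy $T_{qa}(u_{r,h},0)\ge\delta^{O(1)}$ for some $a\le\delta^{-O(1)}$, since otherwise we could apply Lemma~\ref{lem:freq}(2) to the rest. Pigeonholing in $a$ and using \eqref{eq:bracket} again, we get
\[\sum_r[qa,qr,\ldots,qr,q,\ldots,q]\ge\delta^{O(1)}R.\]
Now remove $a$ by \eqref{eq:drop}, and permute the entries.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
\textbf{Step 1: Passing to a piece.}
We have $\|F\|_{U^{s+1}[X]}^{2^{s+1}}=X^{-1}\sum_{|y|<X}\|\Delta_yF\|_{U^s[X]}^{2^s}$. By Lemma~\ref{lem:dual}(3), there are dual functions $D_y$ of order $s$ with
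\[\Big|\sum_xF(x)\,\E_{|y|<X}\ol{F(x+y)}D_y(x)\Big|\gtrsim X.\]
Replace $F(x)$ by $\gamma(x)e(\theta x)$ using Lemma~\ref{lem:pieces}, and apply Lemma~\ref{lem:dual}(2) to the sum over $n$. By H\"older's inequality there is $\delta\gtrsim1$, which we may assume tends to $0$, such that $\sum_{m\sim M}\Phi(m)\ge\delta M$. Here
\[\Phi(m)=\frac1X\sum_{y\in\Z}\big\|n\mapsto\ol{\beta_n}F(y+mn)\big\|_{U^s[H]}^{2^s}=\frac1{H^{s}}\sum_{h\in\Z^s}\Big(\frac1H\sum_n\Delta_h\ol\beta(n)\Big)\sigma(mh).\]
Thus $\Phi\ge0$, and for $m\sim M$ it is a constant multiple of an average of dual functions of order $2^s$.

For $h'\in\Z^{s-1}$ let $w_{h'}(\eta)=H^{-1}|\sum_n\Delta_{h'}\ol\beta(n)e(\eta n)|^2$. Then $w_{h'}\le H$ and $\int_0^1w_{h'}\le1$. Fourier inversion in $h_1$ gives, for $m\sim M$,
\begin{equation}\label{eq:spectral}
\Phi(m)=\frac{X}{mH^s}\sum_{h'\in(-H,H)^{s-1}}\int_0^1w_{h'}(\eta)T_m(\Delta_{mh'}F,\eta)\,d\eta.
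\end{equation}

\textbf{Step 2: Localizing to major arcs.}
We claim that
\begin{equation}\label{eq:PM}
\sum_{m\sim M}[m,\ldots,m]\gtrsim M.
\end{equation}
By \eqref{eq:untwist}, a set $\mf{M}$ of frequencies contributes $O(H|\mf{M}|[m,\ldots,m])$ to \eqref{eq:spectral}.

For a Type I piece, $\Delta_{h'}\ol\beta$ is the indicator of an interval, so $w_{h'}(\eta)\le1/(H\|\eta\|^2)$. The frequencies outside $\mf{M}=\{\eta:\|\eta\|\le\delta^{-2}/H\}$ then contribute $O(\delta^2)$ to $\Phi(m)$, and \eqref{eq:PM} follows.

For a Type II piece, let $R=\delta^{-C'}$ with $C'$ a large constant, so that $R\lesssim1$. Lemma~\ref{lem:insert} gives
\begin{equation}\label{eq:qr}
\sum_{q\le M/R}\ \sum_{\substack{R\le r\le2R\\ qr\sim M}}\Phi(qr)\ge\delta^2M.
\end{equation}
Let $C$ be the constant of Lemma~\ref{lem:freq} for $\ell=2^{s-1}$. Let $\mf{M}$ consist of the $\eta$ with $\|E\eta\|\le R^C/H$ for some $1\le E\le R^C$, so that $H|\mf{M}|\lesssim1$. Fix $q$, $h'$, and $\eta\notin\mf{M}$. Since $q/X\le1/H$, Lemma~\ref{lem:freq}(1), with $\delta^3$ in place of $\delta$, shows that
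\[\sum_{R\le r\le2R}T_{qr}(\Delta_{qrh'}F,\eta)\ll\delta^3R.\]
The weight $w_{h'}$ does not depend on $r$. So the frequencies outside $\mf{M}$ contribute $O(\delta^3M)$ to \eqref{eq:qr}. Each $m$ has $O(R)$ representations as $qr$, and \eqref{eq:PM} follows again.

\textbf{Step 3: Removing the modulus.}
Let $C\ge1$ exceed the constants of Lemma~\ref{lem:insert} (for $\ell=2^s$) and Lemma~\ref{lem:concat}. Suppose that \eqref{eq:PM} holds with $X^{1/C}\le M\le2X^{1/2}$. Apply Lemma~\ref{lem:insert}, with $R=X^{1/(3C^2)}$, to a constant multiple of
\[(M/m)^s[m,\ldots,m]=(M/X)^s\sum_{|h_1|,\ldots,|h_s|\le2X/M}\sigma(mh).\]
We find $\gtrsim M/R$ integers $q\in(M/(4R),M/R]$ with $\sum_{R\le r\le2R}[qr,\ldots,qr]\gtrsim R$. By Lemma~\ref{lem:concat}, each of them has $[q,\ldots,q]\gtrsim1$. So \eqref{eq:PM} holds with $M$ replaced by $M/R$ or $M/(2R)$.

After $O(1)$ repetitions we reach $M<X^{1/C}$. Along a subsequence, either $M\lesssim1$ or $M\ge X^{\Omega(1)}$. In the first case apply \eqref{eq:drop} to each entry. In the second apply Lemma~\ref{lem:concat} with $q=1$ and $R=M/2$. Either way $[1,\ldots,1]\gtrsim1$.
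\end{proof}

\subsection{Controlling a block of digits}
We work in the setting of Lemma~\ref{lem:block}. A \emph{block} is an interval of indices $I=(a,a']$ with $0\le a<a'\le J$. Its \emph{size} is $V_I=P_{a'}/P_a$, and the \emph{value} of $x$ on it is $\lfloor x/P_a\rfloor\bmod V_I$. Say that $x$ is \emph{small on $I$} if $\|x/P_{a'}\|\le1/V_I$. This forces the value to be $0$ or $\pm1$.

Fix $3\le i\le J-2$, and write
\[I_0=(i-1,i],\qquad V=V_{I_0}=X^{1/J+o(1)}.\]
Cut $(0,J]$ at the multiples of $J/20$ and at $1$, $i-1$, $i$, and $J-1$. This gives at most $24$ \emph{coarse} blocks, each of size $\lesssim X^{1/20}$, and $I_0$ is one of them. The function $f$ is a product of $1$-bounded functions of the values on the coarse blocks. The next lemma says that being small on $I_0$ is nearly independent of being small on a coarse block.

\begin{lemma}\label{lem:indep}
Let $I$ be a coarse block, and let $Z_I(m,m')$ count the $|h|\le H$ for which $mh$ is small on $I_0$ and $m'h$ is small on $I$.
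\begin{enumerate}
\item If $I\ne I_0$, then $\E_{m\sim M}Z_I(m,m)\lesssim H/(VV_I)$.
\item If $M\ge X^{1/4}$, then $\E_{m,m'\sim M}Z_I(m,m')\lesssim H/(VV_I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For uniform $x\bmod P_J$, the values on disjoint blocks are independent and uniform. So $\lesssim X/(VV_I)$ integers $|x|\le2X$ are small on both $I_0$ and $I\ne I_0$. The divisor bound now gives (1). Here and below the $O(M)$ pairs with $h=0$ are acceptable, since $M\le2X^{1/2}$.

For (2), majorize $\one_{\|\theta\|\le1/V}$ by a nonnegative trigonometric polynomial of degree at most $V$ with coefficients $O(1/V)$. Majorize $\one_{m\sim M}$ by $\chi(m/M)$, for a fixed nonnegative Schwartz function $\chi$ with Fourier support in $[-1,1]$. Poisson summation gives
\[\#\{m\sim M:mh\text{ is small on }I_0\}\ll\frac MV\#\{|k|\le V:\|kh/P_i\|\le1/M\}.\]
Let $S_k$ count the pairs $m'\sim M$, $|h|\le H$ with $\|kh/P_i\|\le1/M$ and $x=m'h$ small on $I$. The divisor bound gives $S_0\lesssim X/V_I$. It remains to prove that
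\begin{equation}\label{eq:Sk}
S_k\lesssim X/(VV_I)\qquad(0<|k|\le V).
\end{equation}

Suppose that $J/10<i<9J/10$. The number of possible $h$ is
\[\ll(VH/P_i+1)(P_i/M+1)\lesssim VHX^{-1/10}.\]
Hence $S_k\lesssim VX^{9/10}$, which suffices because $V^2V_I\lesssim X^{7/100}$.

Suppose that $i\le J/10$. Then $P_i<M$, so $P_i\mid kh$. Thus $x$ is a multiple of $P_i/(k,P_i)$, which is a divisor of $P_i$ of size at least $P_{i-1}\gtrsim V^2$. If $I$ lies above $I_0$, this condition is independent of the value on $I$, and there are $\lesssim X/(P_{i-1}V_I)$ choices of $x$. Otherwise we use the bound $O(X/P_{i-1})$, together with $P_{i-1}\gtrsim VV_I$. The latter is clear for $I=I_0$. For $I$ below $I_0$ it holds because the cut at $1$ prevents $I$ from being all of $(0,i-1]$. The divisor bound gives \eqref{eq:Sk}.

Finally suppose that $i\ge9J/10$. Then $|kh|\le VH<P_i/2$, so $|kh|\le P_i/M$ and $|x|\le P_i$. If $I$ is $I_0$ or lies below it, there are $\ll P_i/V_I\lesssim X/(VV_I)$ choices of $x$. If $I$ lies above $I_0$, the cut at $J-1$ prevents it from being all of $(i,J]$, so $P_i\lesssim X/(VV_I)$. Again \eqref{eq:Sk} follows from the divisor bound.
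\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
\textbf{Step 1: Removing the coefficients.}
For a Type I piece the triangle inequality gives, for some interval $\mc{I}\subseteq[H]$ and some $\delta\gtrsim1$,
\[\E_{m\sim M}\Big|\sum_{n\in\mc{I}}f(mn)D(mn)\Big|\ge\delta H.\]
For a Type II piece, Cauchy--Schwarz in $n$ gives, with $\mc{I}=[H]$,
\[\E_{m,m'\sim M}\Big|\sum_{n\in\mc{I}}f(mn)D(mn)\ol{f(m'n)D(m'n)}\Big|\ge\delta H.\]
In both cases the inner sum has the form
\begin{equation}\label{eq:inner}
\sum_{n\in\mc{I}}\varphi_i(\lfloor mn/P_{i-1}\rfloor)D^\ast(n)\prod_{j=1}^su_j(m_jn).
\end{equation}
Here $D^\ast$ is a dual function of order $s$, each $m_j$ stands for $m$ or $m'$, and $u_j(x)$ is a $1$-bounded function of the value of $x$ on a coarse block $I_j=(a_j,a_j']$. If $m_j$ stands for $m$, then $I_j\ne I_0$. At most $47$ factors $u_j$ are needed, and we take the remaining ones to be constant, with $m_j=m$ and $I_j=(0,1]$.

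\textbf{Step 2: Freezing the other blocks.}
Let $\eps\gtrsim1$ be small, and define
\[\mc{H}_j=\{|h|\le\eps H:\|m_jh/P_{a_j'}\|\le\eps/V_{I_j},\ \|mh/P_{i-1}\|\le\eps\}.\]
The pigeonhole principle gives $|\mc{H}_j|\gg\eps^3H/V_{I_j}$. For $h\in\mc{H}_j$, let $y(h)\in\Z/V\Z$ be the class of the integer nearest to $mh/P_{i-1}$.

Call $n\in[-H,2H]$ \emph{exceptional} if $\|mn/P_a\|\le s\eps$ or $\|m_jn/P_a\|\le s\eps$ for some $j$ and some $1\le a<J$. For each $a$, only $O(\eps X)$ integers $|x|\le4X$ have $\|x/P_a\|\le s\eps$. By the divisor bound, the number of exceptional $n$ is at most $\eps HX^{o(1)}$ on average over the multipliers, where the $o(1)$ does not depend on $\eps$.

In \eqref{eq:inner}, replace $n$ by $n'=n+h_1+\cdots+h_s$ and average over $h_j\in\mc{H}_j$. This costs $O(\eps H)$. Modulo $P_{a_j'}$, the integer $m_jh_j$ has a representative of size at most $\eps P_{a_j}$, and this representative is $0$ if $a_j=0$. So if neither $n$ nor $n'$ is exceptional, then
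\[u_j(m_jn')=u_j(m_j(n'-h_j)),\qquad\Big\lfloor\frac{mn'}{P_{i-1}}\Big\rfloor\equiv\Big\lfloor\frac{mn}{P_{i-1}}\Big\rfloor+\sum_jy(h_j)\pmod V.\]
Make these substitutions for all $n$, and choose $\eps\gtrsim1$ so that the total error is at most $\delta H/2$ on average.

The modified sum is at least $\delta H/4$ in absolute value for a proportion at least $\delta/4$ of the multipliers. By Lemma~\ref{lem:indep} and Markov's inequality, we can fix such multipliers for which in addition
\begin{equation}\label{eq:Z}
Z_{I_j}(m,m_j)\lesssim H/(VV_{I_j})\qquad(1\le j\le s).
\end{equation}
Now fix $n$, and apply Lemma~\ref{lem:dual}(1) to $D^\ast$. We obtain $y_0\in\Z/V\Z$ and $1$-bounded functions $\zeta_j$, with $\zeta_j$ independent of $h_j$, such that
\begin{equation}\label{eq:cyl}
\Big|\E_{h_j\in\mc{H}_j}\varphi_i\Big(y_0+\sum_jy(h_j)\Big)\prod_j\zeta_j(h)\Big|\gtrsim1.
\end{equation}

\textbf{Step 3: Passing to the Gowers norm.}
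If $h,h'\in\mc{H}_j$ and $y(h)=y(h')$, then $h-h'$ is counted by $Z_{I_j}(m,m_j)$. By \eqref{eq:Z} and the lower bound for $|\mc{H}_j|$, the law of $y(h_j)$ has density $\lesssim1$ with respect to the uniform measure on $\Z/V\Z$.

Apply \eqref{eq:box} to \eqref{eq:cyl}, and then fix the variables $h_j^{(1)}$. The resulting average depends only on the independent variables $y_j=y(h_j^{(0)})$. Its factor with $\omega=0$ is $\varphi_i(y_0+\sum_jy_j)$. Every other factor is independent of at least one $y_j$, and so is each of the densities. Therefore \eqref{eq:box2} gives $\|\varphi_i\|_{U^s}\gtrsim1$.
\end{proof}

\subsection{Evaluating the model sum}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By the Chinese remainder theorem,
\[\prod_{i=1}^t\Lambda_Q(\psi_i(n))=\sum_{(a_p)}\prod_p\Big(\frac{-1}{p-1}\Big)^{|\operatorname{supp}a_p|}e\Big(\frac1p\sum_ia_{p,i}\psi_i(n)\Big).\]
Here $a_p\in(\Z/p\Z)^t$, subject to the condition that for each $i$ the primes with $a_{p,i}\ne0$ have product at most $Q$. Collect the terms as $\sum_\Theta C(\Theta)e(\Theta\cdot n)$. Every $\Theta$ which occurs has squarefree order $q(\Theta)\le Q^t\le G^{k/40}$.

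For all but $O(1)$ primes $p$, the forms $\dot\psi_i$ are nonzero and pairwise independent modulo $p$. Fix such a prime, a support $S$, and a value for $\sum_ia_{p,i}\dot\psi_i$. If $|S|=1$, there is at most one choice of $a_p$, and there is none if the value is $0$. If $|S|\ge2$, there are at most $p^{|S|-2}$ choices. Thus the nonzero $a_p$ giving a specified value have total absolute weight $O(1/p)$, and this improves to $O(1/p^2)$ for the value $0$. These bounds hold trivially for the remaining primes. It follows that
\begin{equation}\label{eq:coef}
|C(\Theta)|\ll q(\Theta)^{-9/10}.
\end{equation}

Consider first the terms with $W\Theta=0$, which are those with $\sum_ia_{p,i}\dot\psi_i\equiv0\pmod p$ for all $p\nmid W$. Dropping the condition involving $Q$ changes their sum by $\ll\sum_{r>Q}r^{-2+o(1)}\ll Q^{-1/2}$. The unrestricted sum factors over the primes. A prime $p\nmid W$ contributes $\mf{S}_p$, and a prime $p\mid W$ contributes $\prod_i\frac{p}{p-1}\one_{p\nmid\psi_i(n)}$. Summing over $n\in\mc{P}^\ast$ gives the stated main term.

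For the other terms, expand the coprimality condition in the $W^d$ characters modulo $W$. This changes each $q(\Theta)$ by a bounded factor, keeps it squarefree, and preserves the condition $W\Theta\ne0$. The new orders are at most $WQ^t\le G^{k/40}$. Use \eqref{eq:coef} together with Lemma~\ref{lem:small} for orders up to $k^{2A}$, and with Lemma~\ref{lem:sieve} on dyadic ranges of larger orders. Since $8\eps\le2/25$, these terms contribute
\[\ll|\mc{P}|\Big(k^{O(1)}\exp(-\Omega(\sqrt k))+\sum_{2^j\ge k^{2A}}2^{-j/2}\Big)\ll k^{-A}|\mc{P}|.\]
If $\mc{P}^\ast$ is empty there is nothing to prove. Otherwise $|\mc{P}|\ll|\mc{P}^\ast|$ by Lemma~\ref{lem:residue}, and $k\gg\log N$.
\end{proof}

\appendix
\section{Cauchy--Schwarz estimates}\label{app}

Let $h_1,\ldots,h_s$ be independent random variables, and let $\zeta_j(h)$ be a $1$-bounded function which does not depend on $h_j$. Applying Cauchy--Schwarz $s$ times (see \cite[Appendix~B]{GT10}) gives
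\begin{equation}\label{eq:box}
\Big|\E_hu(h)\prod_j\zeta_j(h)\Big|^{2^s}\le\E_{h^{(0)},h^{(1)}}\prod_{\omega\in\{0,1\}^s}\mc{C}^{|\omega|}u\big(h_1^{(\omega_1)},\ldots,h_s^{(\omega_s)}\big),
\end{equation}
where $h^{(0)}$ and $h^{(1)}$ are independent copies of $h$. In particular, on a finite abelian group $\Gamma$,
\begin{equation}\label{eq:box2}
\Big|\E_{h\in\Gamma^s}u(h_1+\cdots+h_s)\prod_j\zeta_j(h)\Big|\le\|u\|_{U^s}.
\end{equation}
For $s\ge2$, a restriction on a single variable can be absorbed into one of the $\zeta_j$. Embedding in a cyclic group, we get
\begin{equation}\label{eq:box3}
\Big|\sum_{h_j\in\mc{H}_j}u(x+h_1+\cdots+h_s)\prod_j\zeta_j(h)\Big|\ll X^s\|u\|_{U^s[X]}
\end{equation}
whenever the sets $\mc{H}_j\subseteq\Z$ and the support of $u$ lie in intervals of length $O(X)$.

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
For (1), substitute $z\mapsto z-\sum_ih_iv_i$. The $j$th factor becomes $u_j(z+xv_j+\sum_ih_i(v_j-v_i))$, which does not involve $h_j$.

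For (2), write $\sum_xu(x)D(x)=\E_{h_2,\ldots,h_s\in[X]}\sum_{h_1}(uD)(h_1+\cdots+h_s)$, and apply (1) and \eqref{eq:box3}.

For (4), take $\Gamma=(\Z/PV\Z)^s$. Let $v_1,\ldots,v_s$ be its standard basis, and let $v_{s+1}=0$. For $j\le s$, let $u_j(z)$ be the product of $\mc{C}^{|\omega|}\varphi(\lfloor\omega\cdot z/P\rfloor)$ over the $\omega$ whose first nonzero coordinate is the $j$th. Let $u_{s+1}$ be the indicator that $\|z_j/P\|\le\eps/s$ for all $j$, and let $\lambda\ge(\eps/s)^s$ be its mean. The resulting dual function is
\[D'(x)=\E_zu_{s+1}(z)\prod_{\omega\ne0}\mc{C}^{|\omega|}\varphi(\lfloor(x+\omega\cdot z)/P\rfloor).\]
On the support of $u_{s+1}$, the integers $y_j$ nearest to $z_j/P$ are independent and uniform modulo $V$. If $\|x/P\|>\eps$, then $\lfloor(x+\omega\cdot z)/P\rfloor=\lfloor x/P\rfloor+\omega\cdot y$. This proves (4). Taking $P=1$ and omitting $u_{s+1}$ proves (3).
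\end{proof}

We end with the generalized von Neumann inequality of \cite{GT10}, in a form with polynomial losses.

\begin{lemma}\label{lem:gvn}
Consider a $(d,t,L)$-system at scale $N$ and a convex set $K\subseteq[-N,N]^d$. Let $X=(d+1)LN$, and let $u_1,\ldots,u_t$ be $1$-bounded and supported on $[X]$. Then
\[\Big|\sum_{n\in K\cap\Z^d}\prod_{i=1}^tu_i(\psi_i(n))\Big|\ll N^d\min_i\|u_i\|_{U^{t+1}[X]}^{1/(t+2)}+N^{d-1}.\]
\end{lemma}

\begin{proof}
Suppose that the minimum is attained at $i=1$. Choose bounded vectors $v_1,\ldots,v_{t+1}\in\Z^d$ with $\dot\psi_1(v_j)\ne0$ for all $j$ and $\dot\psi_j(v_j)=0$ for $2\le j\le t$. For $1/N\le\eps\le1$, shift $n$ by $\sum_ja_jv_j$ and average over $a_j\in[\eps N]$. By convexity this costs $O(\eps N^d)$. For fixed $n$ and $j\ge2$, the factor $u_j$ does not depend on $a_j$. So \eqref{eq:box3}, with $h_j=a_j\dot\psi_1(v_j)$, bounds the average by $O(\eps^{-t-1}\|u_1\|_{U^{t+1}[X]})$. Take $\eps=\max(\|u_1\|_{U^{t+1}[X]}^{1/(t+2)},1/N)$.
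\end{proof}

\end{document}
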